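# Hecke equivariant integral models of Shimura varieties

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** We classify the normal, Hecke equivariant integral models that lie over the integral canonical model of a Shimura variety of Hodge type with simple adjoint group. The prime is odd and unramified, and the level at it is arbitrarily deep. Every such model is pulled back from a stack of truncated Barsotti–Tate groups with $G$-structure. Consequently the singularities that can occur, and the existence of regular or semistable equivariant models, depend only on the local Shimura datum. The main step is a scheme-theoretic form of the Hecke orbit conjecture modulo all powers of $p$.

**Key words**: Shimura varieties, integral models, Hecke orbits, Igusa varieties, and Barsotti–Tate groups.

**MSC 2020**: Primary 11G18, 14G35, 14L05, and 14D23.

## 1. Introduction

Let $(G,X)$ be a Shimura pair of Hodge type such that $G^{\rm ad}$ is simple over $\mathbb Q$. Let $p$ be an odd prime such that $G_{\mathbb Q_p}$ extends to a reductive group scheme $\mathcal G$ over $\mathbb Z_p$. We put $H:=\mathcal G(\mathbb Z_p)$ and $\Gamma:=G(\mathbb A_f^{(p)})$.

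Let $k:=\overline{\mathbb F}_p$ and let $O$ be the ring of integers of a finite extension of $W(k)[\frac1p]$. We fix an embedding of the reflex field into $W(k)[\frac1p]$ and regard all Shimura varieties as schemes over $O[\frac1p]$. Let $\mu$ be the resulting conjugacy class of Hodge cocharacters of $\mathcal G_{W(k)}$. A hat denotes $p$-adic completion.

Let $\mathcal N$ be the pull back to $O$ of the integral canonical model of $(G,X,H)$. The letter $K$ always denotes a sufficiently small compact open subgroup of $\Gamma$. Thus $\mathcal N$ is a $K$-torsor over a smooth $O$-scheme $\mathcal N_K$.

Milne [Mi] characterized $\mathcal N$ by three properties: the action of $\Gamma$, smoothness, and the extension property. Such models were constructed for all unitary Shimura varieties in [Va], and for abelian type in [Ki] and [KM]; see [BST] and [MY] for the remaining types. At parahoric level there is also a good notion of canonical model, see [PR1] and [MW].

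At deeper level there is no general notion of this kind, and of Milne's three properties only the action of $\Gamma$ can be required without further thought. We show that this action alone forces a model over $\mathcal N$ to be defined in terms of the $p$-divisible group.

**1.1. Definitions.** Let $U$ be an open subgroup of $H$. Choose $r\geq1$ such that $U$ contains the kernel of $H\to\mathcal G(\mathbb Z/p^r)$. Let $\mathcal N_U=\varprojlim\mathcal N_{U,K}$ be the normalization of $\mathcal N$ in ${\rm Sh}(G,X)/U$.

**(a)** An *equivariant model of level $U$* is an algebraic space $\mathcal M$ with an action of $\Gamma$ and a $\Gamma$-morphism $\mathcal M\to\mathcal N$, subject to two axioms:

**(i)** its generic fibre is identified with ${\rm Sh}(G,X)/U$, equivariantly and over $\mathcal N$;

**(ii)** for some $K$ we have $K$-equivariantly $\mathcal M=\mathcal M_K\times_{\mathcal N_K}\mathcal N$, where $\mathcal M_K$ is normal, flat over $O$, and separated of finite type over $\mathcal N_K$.

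We call $\mathcal M$ *complete* if it is proper over $\mathcal N$. By normality, $\mathcal M\to\mathcal N$ factors through $\mathcal N_U$.

**(b)** Let $\mathcal B_n$ be the formal stack over $O$ of $n$-truncated Barsotti–Tate groups with $(\mathcal G,\mu)$-structure, called apertures in [GM]. There is a smooth surjection $\rho_n:\widehat{\mathcal N}_K\to\mathcal B_n$. For $n\geq r$, let $\mathcal B_{n,U}$ be the normalization of $\mathcal B_n$ in the level $U$ cover of its generic fibre. These objects are reviewed in Subsections 2.1 and 2.2. They depend only on $(\mathcal G,\mu,U)$ and $O$.

**(c)** A *Barsotti–Tate model of level $U$* is an adic morphism $\mathfrak M\to\mathcal B_{n,U}$, for some $n\geq r$, with the following properties on smooth charts:

**(i)** it is representable by formal algebraic spaces, separated, and of finite type;

**(ii)** $\mathfrak M$ is normal and flat over $O$;

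**(iii)** it induces an open immersion on rigid generic fibres.

We call $\mathfrak M$ *complete* if the morphism is proper and this open immersion is an isomorphism. We identify $\mathfrak M$ with its pull back to $\mathcal B_{n',U}$ for every $n'\geq n$.

**1.2. Basic Theorem.** **(a)** *For every equivariant model $\mathcal M$ of level $U$ there exists a unique Barsotti–Tate model $\mathfrak M$ of level $U$ for which there is an isomorphism over $\widehat{\mathcal N}_U$*
$$\widehat{\mathcal M}\;\simeq\;\mathfrak M\times_{\mathcal B_n}\widehat{\mathcal N}.$$
*This isomorphism is unique and $\Gamma$-equivariant.*

**(b)** *The rule $\mathcal M\mapsto\mathfrak M$ is a bijection from isomorphism classes of complete equivariant models of level $U$ onto isomorphism classes of complete Barsotti–Tate models of level $U$.*

Call two formal algebraic spaces *smoothly equivalent* if a third one admits a smooth surjection onto each of them.

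**1.3. Corollary.** **(a)** *Let $\mathcal M$ be an equivariant model. If $z,z'\in\mathcal N_K(k)$ lie on the same central leaf, then the formal completions of $\mathcal M_K$ along its fibres over $z$ and $z'$ are isomorphic.*

**(b)** *Let $(G',X',H')$ be a second triple as above, with an isomorphism $(\mathcal G,\mu)\simeq(\mathcal G',\mu')$. Then for every $U$ the complete equivariant models of level $U$ of the two Shimura varieties are in natural bijection, and corresponding models have smoothly equivalent completions. In particular, one of the two varieties has a complete equivariant model that is regular (resp. Cohen–Macaulay, resp. semistable) if and only if the other one does.*

The Basic Theorem rests on the following strengthening of the Hecke orbit conjecture.

**1.4. Theorem.** *Let $m\geq1$. Every $\Gamma$-stable closed subscheme of $\mathcal N\otimes O/p^m$, reduced or not, is the inverse image of a closed substack of $\mathcal B_n\otimes O/p^m$ for some $n$.*

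Here is an example of how models pass from one Shimura variety to another.

**1.5. Corollary.** *Let $G$ be the group of unitary similitudes, with rational multiplier, of a hermitian plane over a CM field of degree $2d$. Assume that all signatures are $(1,1)$ and that $p$ splits completely in this field, so that $\mathcal G=\mathbb G_m\times{\rm GL}_2^d$. Let $U=\mathbb Z_p^\times\times U_1\times\cdots\times U_d$, with arbitrary open subgroups $U_i\subset{\rm GL}_2(\mathbb Z_p)$. Then, after a finite extension of $O$, there is a complete equivariant model of level $U$ whose completion is smoothly equivalent to that of a product of $d$ semistable curves.*

**1.6. On the proof of the Basic Theorem and literature.** The proof has three parts.

The first part shows that all $\Gamma$-orbits in an Igusa variety are dense (Proposition 3.1). It combines two deep known results. One is the Hecke orbit conjecture of Chai and Oort (see [Ch] and [Oo]), proved for Hodge type by D'Addezio and van Hoften [DH]. The other is the description of the components of Igusa varieties by Kret and Shin [KS]; see also [HX].

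The second part passes from closed subsets to coherent subsheaves (Theorem 3.3). Over an Artinian ring, the fibre of the map to the stack of Barsotti–Tate groups is a flat deformation of an Igusa variety. We show that stable subsheaves on such a fibre are constant, and that this gives a descent datum at a finite truncation level. Using Igusa varieties to trivialize the geometry transversal to a leaf is an idea of Oort, Mantovan, and Caraiani–Scholze (see [Oo] and [CS]).

The third part proves an equivariant Chow lemma. It presents every equivariant model by one ideal, one open subscheme, and one equivalence relation. Theorem 3.3 applies to all three.

The closest earlier result that we know is [DH], which treats reduced subschemes of the special fibre. In [PR1] and [MY] a relation to local moduli is part of the definition of a canonical model; here such a relation is a conclusion. For particular models below parahoric level, see [Sc] and [PR2].

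Two limitations should be stated. The Basic Theorem makes the existence of regular or semistable equivariant models a local problem, but we do not solve that problem in general. We also do not treat $p=2$ or Shimura pairs that are not of Hodge type.

## 2. Complements on Shimura varieties

Subsections 2.1 and 2.4 list the results on Shimura varieties that we use. Subsection 2.2 and Lemma 2.3 concern formal models. Lemma 2.5 concerns components of Igusa varieties.

**2.1. The stacks $\mathcal B_n$.** Let $\mathcal B_\infty:=\varprojlim\mathcal B_n$. The following facts are contained in [GM], [IKY], and [MY].

**(i)** Each $\mathcal B_n$ is a quasi-compact, smooth $p$-adic formal Artin stack over $O$ with affine diagonal. The transition maps are smooth and surjective.

**(ii)** There is a compatible system of formally étale maps $\rho:\widehat{\mathcal N}_K\to\mathcal B_\infty$, which is $\Gamma$-equivariant for the trivial action on $\mathcal B_\infty$. Its truncations $\rho_n$ are smooth and surjective.

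**(iii)** For a perfect $k$-algebra $R$, the objects of $\mathcal B_\infty(R)$ are the $F$-crystals over $W(R)$ with $\mathcal G$-structure of type $\mu$. On such points $\rho$ is the crystalline realization.

**(iv)** An object of $\mathcal B_n(R)$, with $R$ $p$-adically complete, has an étale realization, which is a $\mathcal G(\mathbb Z/p^n)$-torsor over $R[\frac1p]$. On $\widehat{\mathcal N}_K$ it gives the principal level $p^n$ cover.

The stacks $\mathcal B_n$ and the étale realization commute with products of pairs $(\mathcal G,\mu)$. By (i), if $S$ and $S'$ are schemes over $\mathcal B_\infty$, then $S\times_{\mathcal B_\infty}S'$ is the limit of the schemes $S\times_{\mathcal B_n}S'$, each of which is affine over $S\times_OS'$.

**2.2. The stacks $\mathcal B_{n,U}$.** Let $n\geq r$ and let ${\rm Spf}(R)\to\mathcal B_n$ be smooth. The quotient by $U$ of the torsor of 2.1 (iv) is a finite étale $R[\frac1p]$-algebra. Let $R_U$ be the normalization of $R$ in it. It is finite over the regular, excellent ring $R$.

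Let $R\to R'$ be a $p$-completely smooth map. The completed local rings of $R_U\otimes_RR'$ at maximal ideals are power series rings over those of $R_U$, and so they are normal. Hence $R_U\otimes_RR'=R'_U$.

The rings $R_U$ therefore define a finite morphism $\mathcal B_{n,U}\to\mathcal B_n$, compatible with increasing $n$. Since completion preserves normality for excellent rings, we have
$$\widehat{\mathcal N}_{U,K}=\mathcal B_{n,U}\times_{\mathcal B_n}\widehat{\mathcal N}_K.\tag{1}$$

**2.3. Lemma.** *Let $T$ be a formal scheme of finite type over $O$. Let $M$ and $M'$ be $O$-flat formal algebraic spaces, separated and of finite type over $T$, whose generic fibres are open in that of $T$. Then there is at most one $T$-morphism $M\to M'$.*

*Proof:* The equalizer of two such morphisms is closed in $M$ and has the same generic fibre as $M$. Its ideal is therefore killed by a power of $p$, and so it is zero. $\square$

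**2.4. Igusa varieties.** Let $x\in\mathcal N(k)$, and let $b\in G(W(k)[\frac1p])$ describe its $F$-crystal. Let $J_b$ be the $\sigma$-centralizer of $b$. Let $C=\varprojlim C_K$ be the central leaf through $x$. Let ${\rm Ig}_b$ be the perfect Igusa variety at infinite level away from $p$. It classifies points of $\mathcal N$ over perfect $k$-algebras together with an isomorphism between their $F$-crystal with $\mathcal G$-structure and that of $x$. It carries commuting actions of $\Gamma$ and $J_b(\mathbb Q_p)$. We use five facts.

**(i)** The scheme $C_K$ is smooth over $k$, and it is finite if $b$ is basic. The scheme ${\rm Ig}_b$ is a pro-étale torsor over the perfection of $C$ under a compact open subgroup $H_b$ of $J_b(\mathbb Q_p)$. See [HK] and [HX, Sect. 2].

**(ii)** Let $\kappa\supset k$ be an algebraically closed field, and let $a\in\mathcal N(\kappa)$ lie in the Newton stratum of $x$. Then the perfection of ${\rm Spec}(\kappa)\times_{\mathcal B_\infty}\mathcal N$, formed using $a$, is $\Gamma$-isomorphic to ${\rm Ig}_b\otimes_k\kappa$.

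Indeed, by [DHKZ] the perfect special fibre of $\mathcal N$ is the fibre product, over the stack of $G$-isocrystals, of the stack in 2.1 (iii) and of an Igusa stack through which $\Gamma$ acts. So the fibre in question depends only on the $G$-isocrystal of $a$.

**(iii)** The only non-empty closed subset of $C_K$ that is stable under all prime-to-$p$ Hecke correspondences is $C_K$. This is the main theorem of [DH].

**(iv)** If $b$ is not basic, then the $\Gamma$-module of locally constant complex valued functions on ${\rm Ig}_b$ is $\bigoplus_\pi\pi|_\Gamma$. Here $\pi$ runs, with multiplicity one, through the characters of $G(\mathbb Q)\backslash G(\mathbb A)$ that are trivial on the inverse image in $G(\mathbb R)$ of the identity component of $G^{\rm ad}(\mathbb R)$. See [KS, Thm. A].

**(v)** Let $b$ be basic and let $\tilde x\in{\rm Ig}_b(k)$ lift $x$. There is a connected reductive $\mathbb Q$-group $I$ with $I_{\mathbb Q_p}=J_b$, such that each $\gamma\in I(\mathbb Q)\subset J_b(\mathbb Q_p)$ maps $\tilde x$ into its own $\Gamma$-orbit. This is the group of self-quasi-isogenies of $x$; see [KMS, Thm. 6].

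We also use weak approximation in the following form (see [Sa, Sect. 3]). If $I$ is a connected reductive $\mathbb Q$-group and $I_{\mathbb Q_p}$ is an inner form of an unramified group, then $I(\mathbb Q)$ is dense in $I(\mathbb R)\times I(\mathbb Q_p)$.

**2.5. Lemma.** *Every $\Gamma$-invariant locally constant function on ${\rm Ig}_b$ is constant.*

*Proof:* Suppose first that $b$ is not basic. A character $\pi$ as in 2.4 (iv) that is trivial on $\Gamma$ is a continuous character of $G(\mathbb R)\times G(\mathbb Q_p)$ trivial on $G(\mathbb Q)$. By weak approximation it is trivial. So the space of invariants has dimension one.

Suppose now that $b$ is basic, and let $\varphi$ be an invariant function. By 2.4 (v), the function $h\mapsto\varphi(\tilde xh)$ is constant on $I(\mathbb Q)\cap H_b$. This subgroup is dense in $H_b$, so $\varphi$ is constant on the fibre over $x$. As $C_K$ is finite, 2.4 (iii) shows that $\Gamma$ acts transitively on $C(k)$. The Lemma follows. $\square$

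## 3. Hecke stable subsheaves

We treat in turn fibres over fields, fibres over Artinian rings, and the general case.

Let $A$ be an Artinian local $O$-algebra whose residue field $\kappa$ is algebraically closed of characteristic $p$. For $a\in\mathcal N(A)$ we put
$$F_A:={\rm Spec}(A)\times_{\mathcal B_\infty}\mathcal N=\varprojlim_{n,K}\ {\rm Spec}(A)\times_{\mathcal B_n}\mathcal N_K .$$
By 2.1 (ii), this is a limit of smooth $A$-schemes along affine maps. Hence $F_A$ is flat over $A$, and its special fibre $F_\kappa$ is reduced. The group $\Gamma$ acts on $F_A$ over $A$ through the second factor. The point $a$ gives a section $s:{\rm Spec}(A)\to F_A$.

**3.1. Proposition.** *The only non-empty $\Gamma$-stable closed subset of $F_\kappa$ is $F_\kappa$.*

*Proof:* By 2.4 (ii) we may replace $F_\kappa$ by ${\rm Ig}_b\otimes\kappa$. Let $Z$ be a non-empty stable closed subset. We ignore perfections, as they do not change the topology.

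**Step 1. The image in the leaf.** The map ${\rm Ig}_b\to C_K$ is integral. So the image $Z_0$ of $Z$ in $C_K\otimes\kappa$ is closed, and it is Hecke stable. We claim that $Z_0=C_K\otimes\kappa$.

The set $Z_0$ is defined over the function field of an integral $k$-variety $\Sigma$. Its closure in $C_K\times\Sigma$ is Hecke stable, because inverse images under finite étale maps commute with taking closures. If $Z_0$ were a proper subset, the fibre of this closure over a general $k$-point of $\Sigma$ would be a non-empty, proper, Hecke stable closed subset of $C_K$. This contradicts 2.4 (iii).

**Step 2. The Igusa tower.** Let $H'$ be an open normal subgroup of $H_b$. Put $T':=({\rm Ig}_b/H')\otimes\kappa$ and $T:=T'/K$. The image $Z'$ of $Z$ in $T'$ is closed and $\Gamma$-stable. It is therefore the inverse image of a closed subset of $T$.

By Step 1 this subset surjects onto $C_K\otimes\kappa$. As $T$ is finite étale over this smooth scheme, the subset contains a connected component of $T$. So $Z'$ contains a non-empty open and closed subset $V$ of $T'$.

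The union of the $\Gamma$-translates of $V$ is $K$-stable, and its image in $T$ is a union of connected components. Thus this union is open, closed, and defined over $k$. By Lemma 2.5 it equals $T'$. So $Z'=T'$ for every $H'$, and hence $Z$ is everything. $\square$

For a finite $A$-module $M$, let $\widetilde M:=M\otimes_A\mathcal O_{F_A}$. It is a $\Gamma$-equivariant sheaf, and the functor $M\mapsto\widetilde M$ is exact.

**3.2. Proposition.** *Every $\Gamma$-stable quasi-coherent subsheaf of $\widetilde M$ equals $\widetilde N$ for an $A$-submodule $N$ of $M$.*

*Proof:* As $F_\kappa$ is reduced, Proposition 3.1 shows that the only stable quasi-coherent subsheaves of $\widetilde\kappa=\mathcal O_{F_\kappa}$ are $0$ and $\widetilde\kappa$. If $f$ is an invariant function on $F_\kappa$, then $f-s^*f$ generates a proper stable ideal. So $H^0(\widetilde\kappa)^\Gamma=\kappa$.

By left exactness and induction, the length of $H^0(\widetilde M)^\Gamma$ is at most the length of $M$. The map $M\to H^0(\widetilde M)^\Gamma$ is split by $s$. It is therefore bijective.

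By flatness, $\mathcal Hom(\widetilde M_1,\widetilde M_2)$ is the sheaf attached to ${\rm Hom}_A(M_1,M_2)$. Taking invariant sections gives
$${\rm Hom}(\widetilde M_1,\widetilde M_2)^\Gamma={\rm Hom}_A(M_1,M_2).\tag{2}$$

Now let $\mathcal E\neq0$ be a stable quasi-coherent subsheaf of $\widetilde M$. Choose a composition series $(M_i)$ of $M$, and let $i$ be minimal with $\mathcal E\cap\widetilde M_i\neq0$. This intersection embeds into $\widetilde M_i/\widetilde M_{i-1}\simeq\widetilde\kappa$, and so it is equivariantly isomorphic to $\widetilde\kappa$. By (2) it equals $\widetilde N_1$ for a submodule $N_1$ of $M$ of length one. We conclude by induction on the length, applied to $\mathcal E/\widetilde N_1\subset\widetilde{M/N_1}$. $\square$

For the next result, let $\mathfrak X\to\mathcal B_{n_0}\otimes O/p^m$ be a morphism of finite type that is representable by schemes. For $n\geq n_0$ we put
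$$\mathfrak X_n:=\mathfrak X\times_{\mathcal B_{n_0}}\mathcal B_n,\qquad S_K:=\mathfrak X\times_{\mathcal B_{n_0}}\widehat{\mathcal N}_K,\qquad S:=\varprojlim S_K .$$
Let $\mathcal F$ be a coherent sheaf on $\mathfrak X$. We use the same letter for its pull backs.

**3.3. Theorem.** *Every $\Gamma$-stable quasi-coherent subsheaf $\mathcal E$ of $\mathcal F$ on $S$ is the pull back of a coherent subsheaf of $\mathcal F$ on $\mathfrak X_n$, for some $n$.*

*Proof:* By Galois descent, $\mathcal E$ is the pull back of a coherent subsheaf $\mathcal E_K$ on the noetherian scheme $S_K$. Let $\mathcal Q:=\mathcal F/\mathcal E_K$. We consider
$$Y_n:=S_K\times_{\mathfrak X_n}S_K=S_K\times_{\mathcal B_n}\mathcal N_K\qquad\text{and}\qquad Y:=S_K\times_{\mathcal B_\infty}\mathcal N .$$
There are projections $q:Y\to S_K$ and $\pi:Y\to S$. The first is flat, as it is a limit of smooth morphisms. The group $\Gamma$ acts on $Y$ over $S_K$. The map $\pi$ and the canonical identification $\pi^*\mathcal F=q^*\mathcal F$ are equivariant. We obtain a homomorphism
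$$\theta:\pi^*\mathcal E\longrightarrow q^*\mathcal Q .$$

**Step 1. The map $\theta$ vanishes over Artinian points.** Let $a:{\rm Spec}(A)\to S_K$, with $A$ as above. As $A$ is strictly henselian, $a$ lifts to $\tilde a:{\rm Spec}(A)\to S$. The fibre of $q$ over $a$ is $F_A$, and its section $s$ satisfies $\pi\circ s=\tilde a$.

Put $M:=a^*\mathcal F$. The image of $\pi^*\mathcal E|_{F_A}\to\widetilde M$ is stable and quasi-coherent. By Proposition 3.2 it equals $\widetilde N$ for some $N\subset M$. Pulling back along $s$ shows that $N$ is the image of $\tilde a^*\mathcal E=a^*\mathcal E_K$ in $M$. This image is the kernel of $M\to a^*\mathcal Q$. So $\theta$ vanishes on $F_A$.

**Step 2. The map $\theta$ vanishes.** Let ${\rm Spec}(R)$ be open in $S_K$, and let $Q$ be the $R$-module defined by $\mathcal Q$. By primary decomposition, $Q$ embeds into $\prod_{\mathfrak p}Q_{\mathfrak p}/\mathfrak p^jQ_{\mathfrak p}$ for large $j$. Here $\mathfrak p$ runs through the finitely many associated primes of $Q$.

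By [EGA, Ch. 0, Prop. 10.3.1], each $R_{\mathfrak p}/\mathfrak p^jR_{\mathfrak p}$ has a faithfully flat Artinian local extension $A_{\mathfrak p}$ with algebraically closed residue field. So $Q$ embeds into $\prod_{\mathfrak p}Q\otimes_RA_{\mathfrak p}$.

As $q$ is flat, this map remains injective after tensoring with $\mathcal O_Y$. Step 1 now gives $\theta=0$.

**Step 3. Descent.** The map $Y\to\varprojlim Y_n$ is faithfully flat. So ${\rm pr}_2^*\mathcal E_K\to{\rm pr}_1^*\mathcal Q$ vanishes on $\varprojlim Y_n$. The schemes $Y_n$ are noetherian, the transition maps are affine, and $\mathcal E_K$ is coherent. Hence this homomorphism already vanishes on some $Y_n$.

On this $Y_n$ we have ${\rm pr}_2^*\mathcal E_K\subset{\rm pr}_1^*\mathcal E_K$. Exchanging the two factors gives equality. Therefore $\mathcal E_K$ descends along the smooth surjection $S_K\to\mathfrak X_n$. $\square$

Theorem 1.4 is the case $\mathfrak X=\mathcal B_1\otimes O/p^m$ and $\mathcal F=\mathcal O_{\mathfrak X}$.

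## 4. The proof of the Basic Theorem, part I

In this Section we prove part (a). Let $\mathcal M$ be an equivariant model of level $U$. We begin with an equivariant Chow lemma.

**4.1. Proposition.** *There is a $\Gamma$-stable quasi-coherent ideal $\mathcal I$ on $\mathcal N_U$, containing a power of $p$, with the following property. If $P$ and $Q$ are the blow-ups of $\mathcal N_U$ and $\mathcal M$ in $\mathcal I$ and $\mathcal I\mathcal O_{\mathcal M}$, then $Q\to P$ is an open immersion.*

*Proof:* The morphism $\mathcal M_K\to\mathcal N_{U,K}$ is separated, of finite type, and an isomorphism on generic fibres. By the flattening theorem [RG, Part I, Subsect. 5.7], there is a coherent ideal $\mathcal J$ on $\mathcal N_{U,K}$, containing some $p^m$, such that the strict transform of $\mathcal M_K$ is open in the blow-up of $\mathcal J$.

We pull $\mathcal J$ back to $\mathcal N_U$, and we write $\mathcal J_g$ for its translate by $g\in\Gamma$. Let $P_g$ be the blow-up of $\mathcal J_g$, and let $Q_g$ be the strict transform of $\mathcal M$ over $P_g$. As $\Gamma$ acts on $\mathcal M$, every $Q_g\to P_g$ is an open immersion. We put
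$$\mathcal I:=\sum_{g\in\Gamma}\mathcal J_g .$$
This ideal is stable and contains $p^m$. In particular it descends to a coherent ideal on $\mathcal N_{U,K}$.

In a local ring, a sum of ideals can be invertible only if it equals one of its summands. So $P$ is covered by open sets $V$ on each of which some $\mathcal J_g\mathcal O_V$ is invertible. Such a $V$ maps to $P_g$.

The space $Q_g\times_{P_g}V$ is closed in $\mathcal M\times_{\mathcal N_U}V$ and has the same generic fibre. It is also open in $V$, and hence flat over $O$. It is therefore the closure of that generic fibre, which is $Q\times_PV$. Thus $Q\to P$ is an open immersion. $\square$

**4.2. The construction of $\mathfrak M$.** Let $\mathcal I$, $P$, and $Q$ be as in Proposition 4.1. All three descend to level $K$.

**Step 1. Three applications of Theorem 3.3.** We first apply Theorem 3.3 to $\mathcal I/p^m$, using (1). It shows that $\mathcal I$ comes from an ideal on $\mathcal B_{n,U}$ that contains $p^m$, for some $n$. Let $\mathfrak P$ be the formal blow-up of this ideal. As blowing up commutes with flat base change, $\widehat P$ is the pull back of $\mathfrak P$.

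Next, the reduced complement of $Q$ in $P$ is a stable closed subscheme of $P\otimes O/p$. So, after increasing $n$, there is an open substack $\mathfrak Q$ of $\mathfrak P$ whose pull back is $\widehat Q$.

Finally, $Q\times_{\mathcal M}Q$ is a stable closed subscheme of $Q\times_{\mathcal N_U}Q$, because $\mathcal M$ is separated. After increasing $n$ once more, its reduction modulo $p$ is the pull back of a closed substack
$$\mathfrak R\subset(\mathfrak Q\times_{\mathcal B_{n,U}}\mathfrak Q)\otimes O/p .$$

**Step 2. The descent datum.** Put $T:=\widehat{\mathcal N}_{U,K}$ and $Y:=T\times_{\mathcal B_{n,U}}T$. Both projections $Y\to T$ are smooth. Let $M_1$ and $M_2$ be the two pull backs of $\widehat{\mathcal M}_K$ to $Y$. The two pull backs of $\widehat Q_K$ are both equal to $\mathfrak Q_Y$. We therefore have proper surjective morphisms
$$c_i:\mathfrak Q_Y\to M_i\qquad(i=1,2).$$
They have two properties.

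**(i)** We have $c_{i*}\mathcal O=\mathcal O_{M_i}$. The corresponding identity holds for $Q_K\to\mathcal M_K$, which is proper and birational onto a normal space. It passes to $c_i$ by flat base change and the theorem on formal functions.

**(ii)** Two geometric points of $\mathfrak Q_Y$ have the same image under $c_1$ if and only if they have the same image under $c_2$. Indeed, each condition says that they form a point of $\mathfrak R_Y$.

The morphism $(c_1,c_2):\mathfrak Q_Y\to M_1\times_YM_2$ is proper. Let $Z$ be its image, defined by the kernel of $\mathcal O\to(c_1,c_2)_*\mathcal O$. Each projection $Z\to M_i$ is proper, and by (ii) it has finite fibres. It is therefore finite.

The direct image of $\mathcal O_Z$ on $M_i$ is an $\mathcal O_{M_i}$-subalgebra of $c_{i*}\mathcal O$. By (i) it equals $\mathcal O_{M_i}$. So both projections are isomorphisms, and we get a $Y$-isomorphism $M_1\simeq M_2$. It satisfies the cocycle condition by Lemma 2.3.

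**Step 3. Conclusion.** Descent data for algebraic spaces along smooth surjections are effective. We apply this modulo each power of $p$. We obtain $\mathfrak M\to\mathcal B_{n,U}$ whose pull back to $T$ is $\widehat{\mathcal M}_K$.

The conditions of Definition 1.1 (c) can be checked on $T$. The first two hold by the definition of $\mathcal M$. The third holds because $\widehat{\mathcal M}_K$ and $\widehat Q_K$ have the same generic fibre. So $\mathfrak M$ is a Barsotti–Tate model.

The isomorphism in 1.2 (a) is unique by Lemma 2.3. Its conjugates by elements of $\Gamma$ are isomorphisms of the same kind, defined at smaller levels $K$. So it is equivariant.

Finally, suppose that two Barsotti–Tate models over $\mathcal B_{n,U}$ become isomorphic over $T$. By Lemma 2.3 the isomorphism respects the descent data, and so it descends. This proves the uniqueness of $\mathfrak M$ and ends the proof of part (a). $\square$

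## 5. The proof of the Basic Theorem, part II

**5.1. Proof of part (b).** We use Artin's theorem on dilatations [Ar, Thm. 3.2], in the following form. Let $V$ be a scheme of finite type over $O$. Then every proper formal algebraic space over $\widehat V$ that has the same rigid generic fibre as $\widehat V$ is the completion of a proper algebraic space over $V$ that has the same generic fibre as $V$. This algebraic space is unique up to a unique isomorphism.

If $\mathcal M$ is complete, then so is $\mathfrak M$. By the uniqueness in Artin's theorem, $\mathfrak M$ determines $\mathcal M$.

Conversely, let $\mathfrak M$ be a complete Barsotti–Tate model. For every $K$, Artin's theorem turns $\mathfrak M\times_{\mathcal B_n}\widehat{\mathcal N}_K$ into a proper algebraic space $\mathcal M_K$ over $\mathcal N_{U,K}$. Its generic fibre is smooth, and its completion is flat and normal. So $\mathcal M_K$ is flat and normal.

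The maps $\rho_n$ are compatible with the finite étale maps between the $\mathcal N_K$ given by changes of level and by elements of $\Gamma$. By uniqueness, the spaces $\mathcal M_K$ are compatible with pull back along all these maps. Their limit is a complete equivariant model that gives rise to $\mathfrak M$. $\square$

**5.2. Proof of Corollary 1.3.** **(a)** As $\rho$ is formally étale, the formal completions of $\mathcal N_K$ at $z$ and $z'$ are the deformation spaces of two isomorphic objects of $\mathcal B_\infty(k)$. They are therefore isomorphic over $\mathcal B_\infty$. We pull $\mathfrak M$ back to them.

**(b)** The two triples have the same stacks $\mathcal B_{n,U}$, so the Basic Theorem gives the bijection. If $\mathcal M$ and $\mathcal M'$ both correspond to $\mathfrak M$, then $\widehat{\mathcal M}_K\times_{\mathfrak M}\widehat{\mathcal M}'_{K'}$ is smooth and surjective over both factors. The listed properties are local for the smooth topology. They can be read on the completions, because the generic fibres are smooth. $\square$

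**5.3. Proof of Corollary 1.5.** Consider first the modular curve of level $U_iK$. By the stable modification theorem [Te], after a finite extension of $O$ it has a unique semistable model that is proper over the integral canonical model and whose dualizing sheaf is relatively ample.

These conditions are preserved under finite étale base change. By uniqueness, these models for varying $K$ form a complete equivariant model. Let $\mathfrak M_i$ be its Barsotti–Tate model for ${\rm GL}_2$. We use the same $O$ for all $i$, and we take a common $n$.

Let $\mathfrak M$ be the product over $O$ of $\mathfrak M_1,\ldots,\mathfrak M_d$ and of the smooth stack $\mathcal B_n$ for $\mathbb G_m$. It is flat over $O$, with smooth generic fibre and reduced special fibre. So it is normal.

Moreover, $\mathfrak M$ is proper over the stack $\mathcal B_n$ for $\mathcal G$, and its generic fibre is the level $U$ cover. By normality it maps to $\mathcal B_{n,U}$. Thus $\mathfrak M$ is a complete Barsotti–Tate model of level $U$, and part (b) of the Basic Theorem gives the required model. $\square$

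**5.4. Remark.** For smooth models the morphism to $\mathcal N$ in Definition 1.1 (a) is automatic. Let $O=W(k)$. Let $\mathcal M$ be a $\Gamma$-scheme with generic fibre ${\rm Sh}(G,X)/U$ that is a $K$-torsor over a smooth, separated $O$-scheme of finite type. The extension property of $\mathcal N$ gives a unique, and hence equivariant, morphism $\mathcal M\to\mathcal N$. So the Basic Theorem applies to every smooth equivariant model over $W(k)$, whether or not that model has the extension property itself.
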